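\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm,algorithmic,times}
\floatstyle{ruled}\newfloat{subroutine}{htbp}{los}\floatname{subroutine}{Subroutine}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}{Assumption}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\gap}{\operatorname{gap}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\nnz}{\mathrm{nnz}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cD}{\mathcal D}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\tO}{\widetilde O}

\title{Learning the Constraint Map Online: A Quasi-Newton Method with Near-Optimal Oracle Complexity for Semidefinite Programs and Quantum Zero-Sum Games}
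\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
First-order methods access a semidefinite program (SDP) by evaluating its constraint map and the adjoint map. For two decades, the best bound that is polylogarithmic in the dimensions has been $\tO(1/\epsilon)$ evaluations. This bound was recently improved for classical matrix games, by an argument that relies on commutativity. We give a deterministic method that solves normalized SDPs with $\tO(\epsilon^{-2/3})$ evaluations, which is optimal up to logarithmic factors. More generally, we determine the deterministic oracle complexity of quantum zero-sum games. If the payoff observable has norm at most $1$ and its partial transpose has norm at most $\Lambda\ge1$, the complexity is $\widetilde\Theta(\min\{1/\epsilon,(\Lambda/\epsilon)^{2/3}\})$. Our method builds on the online learning view of quasi-Newton updates due to Jiang, Jin and Mokhtari. It runs matrix multiplicative weights on a learned low-rank model and charges each rejected step to the loss of the learner. The loss is measured in a growing matrix metric whose trace stays polylogarithmic.
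\end{abstract}

\section{Introduction}
We consider bilinear games between two players who choose density matrices, that is, positive semidefinite matrices of unit trace:
\begin{equation}\label{eq:game}
\min_{X}\max_{Y}\ f(X,Y)=\tr\big(U(X\otimes Y)\big),\qquad X\in\mathbb C^{n\times n},\quad Y\in\mathbb C^{m\times m}.
\end{equation}
Here $U$ is Hermitian and $\|U\|_\op\le1$. Problem \eqref{eq:game} is a \emph{quantum zero-sum game} with payoff observable $U$ \cite{JW}. The choice $U=\sum_i A_i\otimes e_ie_i^*$ gives
\begin{equation}\label{eq:sdp}
\min_{X\succeq0,\ \tr X=1}\ \max_{i\le m}\ \tr(A_iX),\qquad \|A_i\|_\op\le1,
\end{equation}
to which SDPs with bounded trace reduce. Diagonal $A_i$ give classical matrix games. A first-order method sees only the two partial gradients of $f$. For \eqref{eq:sdp}, an oracle call evaluates $X\mapsto(\tr(A_iX))_i$ and $y\mapsto\sum_iy_iA_i$, and so it amounts to one pass over the data.

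Matrix multiplicative weights (MMW) reaches duality gap $\epsilon$ with $\tO(\epsilon^{-2})$ calls \cite{AK,JW}. Mirror prox \cite{Nem04}, smoothing \cite{Nes07} and optimistic MMW \cite{VVMPJ} need $\tO(1/\epsilon)$ calls. To our knowledge, no better bound with polylogarithmic dependence on $m$ and $n$ is known, even for \eqref{eq:sdp}. Sampling methods such as \cite{GK,GH} use cheaper primitives and take more iterations.

In the classical case, Karmarkar, O'Carroll and Sidford recently broke the $1/\epsilon$ barrier. They obtained $\tO(\epsilon^{-8/9})$ calls \cite{KOS25} and then $\tO(\epsilon^{-2/3})$ calls \cite{KOS26} by learning the payoff matrix in local norms. The latter bound matches the deterministic lower bound of Kornowski and Shamir \cite{KS}; see \cite{WF} for randomized lower bounds. Improvements in running time were left open in \cite{KOS26}.

Two obstacles arise for matrices. (i) The classical analysis uses entrywise multiplicative stability of the iterates. Its matrix analogue is false: $\|E\|_\op\le1$ does not imply $e^{\theta+E}\preceq Ce^{\theta}$ for any absolute constant $C$. (ii) A classical payoff matrix has bounded Frobenius norm in every local norm, which is what makes it learnable. A bounded observable need not have this property. This leaves the following question:
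\begin{quote}
\emph{Can semidefinite programs and quantum games be solved with polynomially fewer than $1/\epsilon$ oracle calls, and what is the optimal number?}
\end{quote}

We settle this question for deterministic methods, up to logarithmic factors. The answer depends on the partial transpose $U^\Gamma$, defined by extending $(A\otimes B)^\Gamma=A\otimes B^\top$ linearly. Suppose that $\|U^\Gamma\|_\op\le\Lambda$ with $\Lambda\ge1$, and let $H=\max\{1,\log(mn)\}$. We propose the quasi-Newton matrix multiplicative weights (QN-MMW) method and prove the following.

\medskip\noindent\textbf{(i) Oracle complexity.} With $3T$ calls, QN-MMW attains duality gap $O(\Lambda H^2T^{-3/2}\log^2T)$. Problem \eqref{eq:sdp} has $U^\Gamma=U$, so it is solved with $\tO(\epsilon^{-2/3})$ calls.

\medskip\noindent\textbf{(ii) Optimality.} Every deterministic method needs $\Omega(\min\{1/\epsilon,(\Lambda/\epsilon)^{2/3}\})$ calls. Thus the better of QN-MMW and mirror prox is near-optimal for every $\Lambda$. In particular, the $1/\epsilon$ barrier is real for unrestricted quantum games.

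\medskip\noindent\textbf{(iii) Computational complexity.} For \eqref{eq:sdp} with $\nnz$ nonzero entries, the total cost is $\tO(\nnz\cdot\epsilon^{-2/3}+(n^3+m)\epsilon^{-8/3})$. For classical games, $n^3$ is replaced by $n$.

\medskip
Our starting point is the quasi-Newton proximal extragradient method of Jiang, Jin and Mokhtari \cite{JJM}, extended to monotone equations in \cite{JM}. In that method, a rejected step exhibits a large secant error of the current Hessian model. These errors are the losses of an online learner, so a bound on the cumulative loss forces long steps. The bound is a squared Frobenius norm, which can grow linearly with the dimension.

We measure the secant error in the norm $\|E\|_W^2=\tr(WE^2)$ instead. The matrix $W$ only grows, and it always dominates the current iterate. This one-sided condition replaces multiplicative stability and removes obstacle (i). In this norm the size of the unknown operator is at most $\Lambda\tr W$, which explains obstacle (ii). To keep $\tr W$ small, we control the movement of the iterates on all dyadic time scales. That idea, and the use of steps of bounded length, come from the prox multi-point method of \cite{KOS26}. We implement it by nested averaging, which resembles a recursive form of Lookahead \cite{ZLHB}.

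\section{Preliminaries}\label{sec:pre}
Let $\cH$ be the real space of block-diagonal Hermitian matrices with blocks of sizes $n$ and $m$, with inner product $\ip{A}{B}=\tr(AB)$. We write $\|\cdot\|_F$, $\|\cdot\|_1$ and $\|\cdot\|_\op$ for the Frobenius, trace and operator norms. We write $\|\cdot\|_\HS$ for the Hilbert--Schmidt norm of a linear map on $\cH$. Let $\cZ\subset\cH$ be the set of all $X\oplus Y$ with $X,Y$ density matrices. After dividing $U$ by $\Lambda$, we may assume the following.

\begin{assumption}\label{ass}
$\|U\|_\op\le1$ and $\|U^\Gamma\|_\op\le1$.
\end{assumption}

Besides \eqref{eq:sdp}, the assumption covers every game whose referee uses local measurements and classical communication and pays amounts in $[-1,1]$. Indeed, then $U=\sum_\omega u_\omega P_\omega$ with $|u_\omega|\le1$, where both $\{P_\omega\}$ and $\{P_\omega^\Gamma\}$ consist of positive semidefinite matrices summing to $I$.

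Define the linear map $F$ on $\cH$ by $\ip{F(X\oplus Y)}{X'\oplus Y'}=f(X,Y')-f(X',Y)$. An \emph{oracle call} returns $F(S)$ for a chosen $S\in\cH$. If only points of $\cZ$ may be queried, linearity simulates such a call with two. The map $F$ is skew-adjoint, and
\begin{equation}\label{eq:F}
\|F(S)\|_\op\le\|S\|_1\quad(S\in\cH),\qquad \|F(Z)\|_\op\le1\quad(Z\in\cZ).
\end{equation}
The duality gap of $Z\in\cZ$ is $\gap(Z)=\max_{Z'\in\cZ}\ip{F(Z)}{Z'}\ge0$.

\medskip\noindent\textbf{Matrix Multiplicative Weights Framework.} For $\theta=\theta^{(1)}\oplus\theta^{(2)}\in\cH$, let
\[
\Psi(\theta)=\sum_{i=1}^2\log\tr e^{\theta^{(i)}},\qquad Z(\theta)=\nabla\Psi(\theta)=\bigoplus_{i=1}^2\frac{e^{\theta^{(i)}}}{\tr e^{\theta^{(i)}}},\qquad q(\theta)=Z(\theta)^{1/2}.
\]
Then $\Psi(0)\le H$ and $\Psi(\theta)\ge\max_{Z'\in\cZ}\ip{\theta}{Z'}$. If $\theta$ is a weighted sum of vectors $F(Z_t)$, then $\Psi(\theta)$ divided by the total weight bounds the gap of the weighted average of the $Z_t$. Our goal is therefore to accumulate a large total weight while keeping $\Psi$ small.

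Let $\cD(\theta',\theta)=\Psi(\theta')-\Psi(\theta)-\ip{\theta'-\theta}{Z(\theta)}$. The following facts are standard; a proof is in Appendix~\ref{app:entropy}.

\begin{lemma}\label{lem:entropy}
(a) $\cD(\theta',\theta)\ge\|q(\theta')-q(\theta)\|_F^2$.
(b) If $\|E\|_\op\le1$, then $\cD(\theta+E,\theta)\le\|Eq(\theta)\|_F^2$.
(c) If $\bar\theta=(1-\lambda)\theta+\lambda\theta'$ with $\lambda\in[0,1]$, then
\[
\Psi(\theta)-\Psi(\bar\theta)\ge\lambda\big(\Psi(\theta)-\Psi(\theta')\big)+(1-\lambda)\|q(\bar\theta)-q(\theta)\|_F^2+\lambda\|q(\bar\theta)-q(\theta')\|_F^2.
\]
\end{lemma}

For a positive definite $W\in\cH$, let $\cJ_W(E)=\frac12(WE+EW)$. This is a positive definite map on $\cH$, and it is monotone in $W$. It defines the pair of dual norms
\[
\|E\|_W^2=\ip{E}{\cJ_WE}=\tr(WE^2),\qquad \|S\|_{W,*}^2=\ip{S}{\cJ_W^{-1}S}.
\]

\section{Quasi-Newton Matrix Multiplicative Weights Method}\label{sec:method}
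The method is given in Algorithm~\ref{alg:main}. It takes $T=2^K\ge5760H$ steps, with parameters
\begin{equation}\label{eq:par}
\begin{gathered}
\gamma=1-\frac1K,\qquad a=10^{-4},\qquad w=7K^2H,\qquad \rho=\sqrt{\frac{640H}{T}},\qquad \delta=\frac{3\rho w}{\sqrt T},\\
\eta=\frac{a\rho}{\delta},\qquad N=\Big\lceil\frac{\eta^2}{a\rho^2}\Big\rceil,\qquad \zeta=\frac\eta N.
\end{gathered}
\end{equation}
Here $\rho$ is a trust radius, $\delta$ is the tolerated model error, and $\eta$ is the target step size. Up to logarithmic factors, they are of order $T^{-1/2}$, $T^{-1}$ and $T^{1/2}$. Since $K\ge13$, we have
\begin{equation}\label{eq:rel}
\gamma^K\ge\tfrac14,\quad \rho\le\tfrac13,\quad \delta\ge14\rho^2,\quad 7\rho\eta\le1,\quad \zeta^2\le\eta\zeta\le a\rho^2,\quad N\le T^2,\quad w\ge32.
\end{equation}

\begin{algorithm}[t]\small
\caption{Quasi-Newton Matrix Multiplicative Weights (QN-MMW)}\label{alg:main}
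\begin{algorithmic}[1]
\STATE \textbf{Global variables:} the matrix $W\leftarrow(K+1)Z(0)$ and the skew-adjoint map $G\leftarrow0$
\STATE Call $\mathsf{Run}(K,0)$ and \textbf{output} $Z_{\rm out}=\sum_t\tau_t\bar Z_t/\sum_t\tau_t$, where $t$ ranges over the accepted steps
\medskip
\STATE \textbf{Procedure} $\mathsf{Run}(k,\theta)$:
\IF{$k=0$}
\STATE $\theta_{\rm out}\leftarrow\mathsf{Step}(\theta)$ \hfill(Subroutine~\ref{alg:step})
\ELSE
\STATE $\theta'\leftarrow\mathsf{Run}(k-1,\theta)$, \ $\theta''\leftarrow\mathsf{Run}(k-1,\theta')$, \ $\theta_{\rm out}\leftarrow(1-\gamma)\theta+\gamma\theta''$
\ENDIF
\STATE $d\leftarrow q(\theta_{\rm out})-q(\theta)$, \ $W\leftarrow W+(K+1)d^2$, \ \textbf{return} $\theta_{\rm out}$
\end{algorithmic}
\end{algorithm}

The method has three stages. In the \textbf{first stage}, it simulates MMW on a model $B$ of $F$, with many tiny steps and no oracle calls. The simulation ends when the total step size reaches $\eta$ or the iterate has moved by more than $\rho$ (Section~\ref{sec:step}).

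In the \textbf{second stage}, the model is tested. If it passes, the step is \emph{accepted}, and we take an extragradient step with the true $F$ at the average simulated point. Otherwise the step is \emph{rejected}, and an online learner corrects $B$ (Section~\ref{sec:learn}). An accepted step is \emph{full} if its size is $\eta$, and \emph{short} otherwise.

In the \textbf{third stage}, each dyadic block of steps that has just ended is pulled slightly back towards its starting point, and its displacement is added to $W$. The calls of $\mathsf{Run}$ form a binary tree of height $K$ whose leaves are the steps. We write $d_v$ for the displacement $d$ of node $v$.

The next proposition reduces the analysis to counting rejected steps. It uses nothing about $B$ except that it is skew-adjoint. The proof is in Appendix~\ref{app:outer}.

\begin{proposition}\label{prop:outer}
Under Assumption~\ref{ass}, we have $\tr W\le w$ throughout Algorithm~\ref{alg:main}, and at most $T/4$ steps are short. If some step is accepted, then $\gap(Z_{\rm out})\le16H/\sum_t\tau_t$.
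\end{proposition}

\subsection{Simulated steps}\label{sec:step}
Let $q=q(\theta)$, and consider a nearby point $(q+s)^2$. Its displacement from $q^2$ is $(qs+sq)+s^2$. We apply the model only to $S=qs+sq$ and neglect $s^2$, whose trace norm is at most $\rho^2$. The reason is that $S$ is small in the dual norm of $W$, even if $W$ does not dominate the new point.

\begin{lemma}\label{lem:dom}
Whenever $\mathsf{Step}(\theta)$ is called, $Z(\theta)\preceq W$. Consequently, with $q=q(\theta)$, we have $\|Eq\|_F\le\|E\|_W$ for all $E\in\cH$. Moreover, if $s\in\cH$ and $\|s\|_F\le\rho$, then $S=qs+sq$ satisfies $\|S\|_{W,*}\le2\rho$ and $\|F(S)\|_\op\le3\rho$.
\end{lemma}

The prediction $BS$ may have a large operator norm, although the true value $F(S)$ does not. We therefore pass it through the following routine, which is implemented in Appendix~\ref{app:cost} and makes no oracle calls.

\begin{definition}\label{def:clip}
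For $R\in\cH$, the routine $\mathsf{Clip}(R)$ returns $P\in\cH$ with $\|P\|_\op\le3\rho$. If $\tr W\le w$, it also guarantees $\|P-R\|_W^2\le\|P'-R\|_W^2+\delta^2/2$ for every $P'\in\cH$ with $\|P'\|_\op\le3\rho$.
\end{definition}

\begin{subroutine}[t]\small
\caption{$\mathsf{Step}(\theta)$}\label{alg:step}
\begin{algorithmic}[1]
\STATE $q\leftarrow q(\theta)$, \ $B\leftarrow\cJ_W^{-1}G\cJ_W^{-1}$, \ $\theta_0\leftarrow\theta$, \ $j\leftarrow0$; query $g\leftarrow F(Z(\theta))$
\WHILE{$j<N$ and $\|q(\theta_j)-q\|_F\le\rho$}
\STATE $s_j\leftarrow q(\theta_j)-q$, \ $S_j\leftarrow qs_j+s_jq$, \ $P_j\leftarrow\mathsf{Clip}(BS_j)$
\STATE \textbf{if} $\|P_j-BS_j\|_W>\delta$ \textbf{then} query $F(S_j)$, call $\mathsf{Learn}(S_j)$ and \textbf{return} $\theta$ \hfill(rejected)\label{line:r1}
\STATE $\theta_{j+1}\leftarrow\theta_j+\zeta(g+P_j)$, \ $j\leftarrow j+1$
\ENDWHILE
\STATE $\tau\leftarrow j\zeta$, \ $\bar Z\leftarrow\frac1j\sum_{i<j}Z(\theta_i)$, \ $\bar S\leftarrow\frac1j\sum_{i<j}S_i$; query $F(\bar S)$
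\STATE \textbf{if} $\|F(\bar S)-B\bar S\|_W>\delta$ \textbf{then} call $\mathsf{Learn}(\bar S)$ and \textbf{return} $\theta$ \hfill(rejected)\label{line:r2}
\STATE Query $F(\bar Z)$, record $(\tau,\bar Z)$ and \textbf{return} $\theta+\frac\tau2F(\bar Z)$ \hfill(accepted)
\end{algorithmic}
\end{subroutine}

Subroutine~\ref{alg:step} makes at most three oracle calls. Its effect on the potential is as follows. Both lemmas of this subsection are proved in Appendix~\ref{app:step}.

\begin{lemma}\label{lem:step}
Let $\theta_{\rm out}=\mathsf{Step}(\theta)$ and $d=q(\theta_{\rm out})-q(\theta)$. Then
\[
\Psi(\theta)-\Psi(\theta_{\rm out})\ge\frac14\|d\|_F^2+\frac{\rho^2}{32}\,\mathbf 1\{\text{the step is short}\}-13a\rho^2.
\]
\end{lemma}

\subsection{Model Update via Online Learning}\label{sec:learn}
A rejected step supplies a direction $S$. Following \cite{JJM}, we associate with it a normalized secant loss, now measured in the current metric:
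\begin{equation}\label{eq:loss}
\ell(B)=\frac{\|F(S)-BS\|_W^2}{\|S\|_{W,*}^2}.
\end{equation}
Let $R=F(S)-BS$. The routine $\mathsf{Learn}(S)$ does nothing if $S=0$. Otherwise it performs the rank-two update
\begin{equation}\label{eq:update}
G\leftarrow G+\frac{(\cJ_WR)\,\ip{S}{\cdot}-S\,\ip{\cJ_WR}{\cdot}}{\|S\|_{W,*}^2}.
\end{equation}
This keeps $G$, and hence $B=\cJ_W^{-1}G\cJ_W^{-1}$, skew-adjoint. For fixed $W$, it is an online gradient step on \eqref{eq:loss} over skew-adjoint maps, and also a least-change secant update in the sense of \cite{DS}. We store $G$ rather than $B$, as in dual averaging. As a result, enlarging $W$ costs the learner no more than the growth of the comparator's norm.

\begin{lemma}\label{lem:regret}
Let $\ell_t$ be the loss and $B_t$ the model at the $t$-th update \eqref{eq:update}, and let $W$ be the final metric. Then $\sum_t\ell_t(B_t)\le\frac12\|\cJ_W^{1/2}F\cJ_W^{1/2}\|_\HS^2$.
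\end{lemma}

\section{Complexity Analysis of QN-MMW}\label{sec:analysis}
We now state the main result. We have not optimized the constants.

\begin{theorem}[Main Theorem]\label{thm:main}
Under Assumption~\ref{ass}, Algorithm~\ref{alg:main} with the parameters \eqref{eq:par} makes at most $3T$ oracle calls and returns $Z_{\rm out}\in\cZ$ with
\[
\gap(Z_{\rm out})\le7\cdot10^6\,\frac{H^2\log_2^2T}{T^{3/2}}.
\]
Consequently, if $\|U\|_\op,\|U^\Gamma\|_\op\le\Lambda$ and $\epsilon\le\Lambda/2$, then $O\big((\Lambda H^2/\epsilon)^{2/3}\log^{4/3}(\Lambda H/\epsilon)\big)$ calls suffice for gap $\epsilon$.
\end{theorem}

\noindent\textbf{Proof.} We argue in three steps. The two lemmas below and Lemma~\ref{lem:regret} are proved in Appendix~\ref{app:main}.

\smallskip\noindent\textbf{Step 1:} We bound the norm of the comparator. This is the only place where the bound on $U^\Gamma$ is used.

\begin{lemma}\label{lem:comp}
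For every positive definite $W=W_1\oplus W_2$,
\[
\|\cJ_W^{1/2}F\cJ_W^{1/2}\|_\HS^2=\tr\big(U^2(W_1\otimes W_2)\big)+\tr\big((U^\Gamma)^2(W_1\otimes W_2^\top)\big)\le\tfrac12(\tr W)^2.
\]
\end{lemma}

Together with Lemma~\ref{lem:regret} and Proposition~\ref{prop:outer}, this gives $\sum_t\ell_t(B_t)\le w^2/4$.

\smallskip\noindent\textbf{Step 2:} We show that every rejection is expensive for the learner.

\begin{lemma}\label{lem:reject}
At every rejected step, $S\ne0$ and $\ell(B)\ge\delta^2/(8\rho^2)$.
\end{lemma}

Hence at most $2\rho^2w^2/\delta^2=2T/9$ steps are rejected.

\smallskip\noindent\textbf{Step 3:} At most $T/4$ steps are short, so at least $T/2$ steps are full and $\sum_t\tau_t\ge\eta T/2$. Since $\eta=a\sqrt T/(3w)$, Proposition~\ref{prop:outer} gives
\[
\gap(Z_{\rm out})\le\frac{32H}{\eta T}=\frac{96Hw}{aT^{3/2}}=\frac{672}{a}\cdot\frac{H^2K^2}{T^{3/2}}.
\]
The last claim follows by applying this bound to $U/\Lambda$. \qed

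\medskip\noindent\textbf{Discussions.} Mirror prox is limited to step sizes of order one. In QN-MMW, a step of size about $\sqrt T$ fails only if the iterate moves by about $T^{-1/2}$ or the learner loses about $1/T$. Both the sum of squared movements and the sum of losses are polylogarithmic. Thus a constant fraction of the steps succeed, and the total weight is about $T^{3/2}$.

The theorem contains the two main bounds of \cite{KOS26}. Diagonal $A_i$ in \eqref{eq:sdp} give simplex--simplex games, and $A_i=e_0a_i^\top+a_ie_0^\top$ with $a_i\perp e_0$ gives Euclidean ball--simplex games. For SDPs in the usual form we obtain the following, proved in Appendix~\ref{app:sdp}.

\begin{corollary}\label{cor:sdp}
Suppose that $\mathrm{OPT}=\max\{\tr(CX):\tr(A_iX)\le b_i\ (i\le m),\ X\succeq0,\ \tr X\le r\}$ is feasible, with $\|C\|_\op,\|A_i\|_\op\le1$ and $|b_i|\le r$. For $0<\epsilon\le r$, a deterministic method using $\tO((r/\epsilon)^{2/3})$ evaluations of the constraint map and its adjoint finds $X\succeq0$ with $\tr X\le r$, $\tr(A_iX)\le b_i+\epsilon$ for all $i$, and $\tr(CX)\ge\mathrm{OPT}-\epsilon$.
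\end{corollary}

\subsection{Characterizing the Computational Cost}
The model has rank $O(T)$, and the method solves no auxiliary SDP or saddle point problem. We work in exact arithmetic and charge $O(k^3)$ operations for a $k\times k$ eigendecomposition.

\begin{theorem}\label{thm:cost}
Apart from its oracle calls, Algorithm~\ref{alg:main} stores $O(T)$ elements of $\cH$ and uses $O(T^4(n^3+m^3))$ operations. The count is $O(T^4(n^3+m))$ for \eqref{eq:sdp}, and $O(T^4(n+m))$ for classical matrix games.
\end{theorem}

The proof is in Appendix~\ref{app:cost}. For \eqref{eq:sdp}, the total cost is below the $\tO((\nnz+n^3+m)/\epsilon)$ bound of mirror prox when $\nnz\gg(n^3+m)\epsilon^{-5/3}$, ignoring logarithms. For classical games the condition is $\nnz\gg(n+m)\epsilon^{-5/3}$. In this regime we obtain a deterministic running time improvement of the kind asked for in \cite{KOS26}. We claim no improvement over the running times of randomized methods.

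\section{A Matching Lower Bound}
For \eqref{eq:sdp}, optimality follows from \cite{KS}. They show that deterministic methods need $\widetilde\Omega(\epsilon^{-2/3})$ two-sided matrix-vector products for classical games with entries in $[-1,1]$ and dimensions polynomial in $1/\epsilon$. These games are the diagonal instances of \eqref{eq:sdp}, with the same oracle.

For general $\Lambda$, we place the Euclidean hard instance of \cite{Nem92,OX} in the first row and column of the density matrices. The norm of $U$ is then governed by the operator norm of that instance, and the norm of $U^\Gamma$ by its Frobenius norm. The proof is in Appendix~\ref{app:lower}.

\begin{theorem}\label{thm:lower}
Let $\Lambda\ge1$, $T\ge1$ and $n=m=2T+3$. For every deterministic method that makes $T$ oracle calls, there is a game with $\|U\|_\op\le1$ and $\|U^\Gamma\|_\op\le\Lambda$ on which its output has gap at least
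\[
\min\Big\{\frac1{6(T+1)},\ \frac{\Lambda}{4(T+1)^{3/2}}\Big\}.
\]
\end{theorem}

Mirror prox needs $O(H/\epsilon)$ calls whenever $\|U\|_\op\le1$ \cite{Nem04}. Combining this with Theorems~\ref{thm:main} and~\ref{thm:lower}, the deterministic oracle complexity in sufficiently high dimension is $\widetilde\Theta(\min\{1/\epsilon,(\Lambda/\epsilon)^{2/3}\})$.

\section{Conclusion}
We showed that a secant model learned online reduces the first-order oracle complexity of normalized semidefinite programs from $\tO(1/\epsilon)$ to $\widetilde\Theta(\epsilon^{-2/3})$. For quantum zero-sum games, the norm of the partial transpose determines how much of this speedup survives. We leave open the exact logarithmic factors, a randomized version of Theorem~\ref{thm:lower}, and a smaller additive term in the running time.

\appendix
\section{Missing Proofs in Sections~\ref{sec:pre} and~\ref{sec:method}}
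\subsection{Proof of Lemma~\ref{lem:entropy}}\label{app:entropy}
It suffices to prove (a) and (b) for one block. We use the Golden--Thompson inequality $\tr e^{A+B}\le\tr(e^Ae^B)$ for Hermitian $A,B$. Adding multiples of $I$ to $\theta$ or $\theta'$ changes neither $q$ nor $\cD$.

For (a), assume $\tr e^\theta=\tr e^{\theta'}=1$, so that $\cD(\theta',\theta)=\tr(e^\theta(\theta-\theta'))$. By Golden--Thompson and the convexity of $\log\tr\exp$,
\[
\tr\big(q(\theta)q(\theta')\big)\ge\tr e^{(\theta+\theta')/2}\ge e^{-\cD(\theta',\theta)/2}\ge1-\cD(\theta',\theta)/2.
\]
Now use $\|q(\theta')-q(\theta)\|_F^2=2-2\tr(q(\theta)q(\theta'))$.

For (b), assume $\tr e^\theta=1$. Since $e^E\preceq I+E+E^2$, we get $\log\tr e^{\theta+E}\le\log\tr(e^\theta e^E)\le\tr(e^\theta E)+\tr(e^\theta E^2)$. The last term is $\|Eq(\theta)\|_F^2$.

For (c), apply (a) to the identity $(1-\lambda)\Psi(\theta)+\lambda\Psi(\theta')-\Psi(\bar\theta)=(1-\lambda)\cD(\theta,\bar\theta)+\lambda\cD(\theta',\bar\theta)$. \qed

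\subsection{Proofs of Lemmas~\ref{lem:dom} and~\ref{lem:step}}\label{app:step}
\begin{proof}[Proof of Lemma~\ref{lem:dom}]
A left child has the same input as its parent. The input of a right child is the output of its left sibling. Following the path from the root to the current leaf gives $q=q(0)+\sum_ud_u$, where $u$ ranges over at most $K$ completed nodes. Hermitian matrices satisfy $(\sum_{i=1}^kA_i)^2\preceq k\sum_{i=1}^kA_i^2$, by the Cauchy--Schwarz inequality applied to the vectors $A_ix$. Hence
\[
Z(\theta)=q^2\preceq(K+1)\Big(Z(0)+\sum_ud_u^2\Big)\preceq W.
\]
It follows that $\|Eq\|_F^2=\tr(Z(\theta)E^2)\le\|E\|_W^2$. Next, $\ip{E}{S}=2\operatorname{Re}\tr(Eqs)\le2\|E\|_W\|s\|_F$ for all $E\in\cH$, so $\|S\|_{W,*}\le2\rho$. Finally, \eqref{eq:F} and $\|q\|_F=\sqrt2$ give $\|F(S)\|_\op\le2\|q\|_F\|s\|_F\le3\rho$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:step}]
For a rejected step, $\theta_{\rm out}=\theta$ and the claim is trivial. Consider an accepted step. Let $\nu\ge1$ be the final value of $j$, so that $\tau=\nu\zeta\le\eta$. Write
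\[
Z=Z(\theta),\quad Z_j=Z(\theta_j),\quad \hat q=q(\theta_\nu),\quad \bar P=\frac1\nu\sum_{j<\nu}P_j,\quad E=F(\bar Z)-g-\bar P,\quad \theta^+=\theta+\tau F(\bar Z).
\]
Then $\theta^+=\theta_\nu+\tau E$ and $\theta_{\rm out}=(\theta+\theta^+)/2$.

\emph{The simulation.} We have $\|g+P_j\|_\op\le1+3\rho\le2$ and $2\zeta\le1$. Lemma~\ref{lem:entropy}(a,b) and \eqref{eq:rel} give
\begin{equation}\label{eq:tiny}
\|q(\theta_{j+1})-q(\theta_j)\|_F^2\le\cD(\theta_{j+1},\theta_j)\le8\zeta^2\le\rho^2.
\end{equation}
Since $\|s_{\nu-1}\|_F\le\rho$, it follows that $\|\hat q-q\|_F\le2\rho$.

As $F$ is skew-adjoint, $\ip{g}{Z_j}=-\ip{F(Z_j)}{Z}$ and $\ip{g}{Z}=0$. Therefore
\[
\ip{g+P_j}{Z_j}=-\ip{F(Z_j)-g-P_j}{Z}+\ip{P_j}{Z_j-Z}.
\]
We have $Z_j-Z=S_j+s_j^2$, and $\ip{BS_j}{S_j}=0$ because $B$ is skew-adjoint. By the test in Line~\ref{line:r1} and Lemma~\ref{lem:dom},
\[
\ip{P_j}{Z_j-Z}=\ip{P_j-BS_j}{S_j}+\ip{P_j}{s_j^2}\le2\rho\delta+3\rho^3\le3\rho\delta.
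\]
Summing $\Psi(\theta_{j+1})-\Psi(\theta_j)\le\zeta\ip{g+P_j}{Z_j}+8\zeta^2$ over $j<\nu$ yields
\begin{equation}\label{eq:sim}
\Psi(\theta_\nu)-\Psi(\theta)\le-\tau\ip{E}{Z}+3\tau\rho\delta+8\tau\zeta.
\end{equation}

\emph{The error.} Let $Q=\frac1\nu\sum_{j<\nu}s_j^2$, so that $\|Q\|_1\le\rho^2$ and $E=F(\bar S)-\bar P+F(Q)$. By Lemma~\ref{lem:dom} and \eqref{eq:F}, $\|E\|_\op\le6\rho+\rho^2\le7\rho$. Both tests were passed, so
\[
\|F(\bar S)-\bar P\|_W\le\|F(\bar S)-B\bar S\|_W+\|B\bar S-\bar P\|_W\le2\delta.
\]
Using $\delta\ge14\rho^2$, we obtain
\[
\|Eq\|_F\le2\delta+\sqrt2\rho^2\le3\delta,\qquad \|E\hat q\|_F\le\|Eq\|_F+7\rho\cdot2\rho\le4\delta.
\]
In particular,
\begin{equation}\label{eq:cross}
\ip{E}{Z_\nu-Z}=\operatorname{Re}\tr\big(E(\hat q+q)(\hat q-q)\big)\le7\delta\cdot2\rho=14\rho\delta.
\end{equation}

\emph{The extragradient step.} Since $\|\tau E\|_\op\le7\rho\eta\le1$ and $\eta\delta=a\rho$, Lemma~\ref{lem:entropy}(a,b) gives
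\begin{equation}\label{eq:extra}
\|q(\theta^+)-\hat q\|_F^2\le\Psi(\theta^+)-\Psi(\theta_\nu)-\tau\ip{E}{Z_\nu}\le16\tau^2\delta^2\le16a^2\rho^2.
\end{equation}
Combining \eqref{eq:sim}, \eqref{eq:cross} and \eqref{eq:extra}, we get
\[
\Psi(\theta^+)-\Psi(\theta)\le17\eta\rho\delta+8\eta\zeta+16a^2\rho^2\le26a\rho^2.
\]
If the step is short, then $\|\hat q-q\|_F>\rho$, and \eqref{eq:extra} gives $\|q(\theta^+)-q\|_F\ge\rho/2$.

Finally, let $d'=q(\theta^+)-q(\theta_{\rm out})$. Lemma~\ref{lem:entropy}(c) with $\lambda=1/2$ gives
\[
\Psi(\theta)-\Psi(\theta_{\rm out})\ge-13a\rho^2+\tfrac12\|d\|_F^2+\tfrac12\|d'\|_F^2\ge-13a\rho^2+\tfrac14\|d\|_F^2+\tfrac18\|d+d'\|_F^2.
\]
Since $d+d'=q(\theta^+)-q$, the claim follows.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:outer}}\label{app:outer}
For a node $v$, let $\Delta_v$ be the value of $\Psi$ at its input minus the value at its output. If $v$ has children $v'$ and $v''$, Lemma~\ref{lem:entropy}(c) with $\lambda=\gamma$ gives
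\[
\Delta_v\ge\gamma(\Delta_{v'}+\Delta_{v''})+\tfrac1K\|d_v\|_F^2.
\]
We unroll this inequality from the root. Every leaf receives the coefficient $\gamma^K$, and every term $\|d_v\|_F^2/K$ receives a coefficient of at least $\gamma^K$. Let $T_s$ be the number of short steps, and put
\[
\Sigma=\frac14\sum_{v\text{ leaf}}\|d_v\|_F^2+\frac1K\sum_{v\text{ internal}}\|d_v\|_F^2+\frac{T_s\rho^2}{32}.
\]
Let $\theta_{\rm fin}$ be the output of the root. By Lemma~\ref{lem:step} and $13aT\rho^2\le H$,
\begin{equation}\label{eq:total}
H-\Psi(\theta_{\rm fin})\ge\Delta_{\rm root}\ge\gamma^K(\Sigma-H).
\end{equation}
By induction on the height, the output of a node of height $k$ minus its input is $\gamma^k$ times the sum of the increments of its leaves. Thus $\theta_{\rm fin}=\frac12\gamma^K\sum_t\tau_tF(\bar Z_t)$. If some step is accepted, then
\begin{equation}\label{eq:gap}
\Psi(\theta_{\rm fin})\ge\frac{\gamma^K}2\Big(\sum_t\tau_t\Big)\gap(Z_{\rm out})\ge0.
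\end{equation}
Otherwise $\theta_{\rm fin}=0$, and again $\Psi(\theta_{\rm fin})\ge0$.

Since $\frac14\le\gamma^K\le1$ and $\Sigma\ge0$, \eqref{eq:total} now gives $\Sigma\le5H$ and $\Psi(\theta_{\rm fin})\le2H$. The second bound and \eqref{eq:gap} prove the bound on the gap. The first gives $T_s\le160H/\rho^2=T/4$ and $\sum_v\|d_v\|_F^2\le5KH$. Therefore $\tr W\le(K+1)(2+5KH)\le w$. \qed

\section{Missing Proofs in Section~\ref{sec:analysis}}\label{app:main}
\subsection{Proof of Lemma~\ref{lem:regret}}
Write $\cJ=\cJ_W$, and define
\begin{align*}
\Pi(G,W)&=\|\cJ^{-1/2}G\cJ^{-1/2}\|_\HS^2-2\ip{F}{G}_\HS\\
&=\|\cJ^{1/2}(F-B)\cJ^{1/2}\|_\HS^2-\|\cJ^{1/2}F\cJ^{1/2}\|_\HS^2.
\end{align*}
Initially $\Pi=0$. When $W$ increases, so do $\cJ$ and $\cJ\otimes\cJ$ in the positive semidefinite order. The first term on the first line is the quadratic form of $(\cJ\otimes\cJ)^{-1}$ evaluated at $G$. Hence updates of $W$ do not increase $\Pi$.

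Now consider an update \eqref{eq:update}. Put $M=\cJ^{1/2}(F-B)\cJ^{1/2}$, $x=\cJ^{-1/2}S$ and $y=Mx=\cJ^{1/2}R$. Since $M$ is skew-adjoint, $\ip{x}{y}=0$. The update replaces $M$ by $M-L$, where $L=(y\ip{x}{\cdot}-x\ip{y}{\cdot})/\|x\|_F^2$. Direct computation gives
\[
\ip{M}{L}_\HS=\|L\|_\HS^2=\frac{2\|y\|_F^2}{\|x\|_F^2}=2\ell(B).
\]
So $\Pi$ decreases by exactly $2\ell(B)$. At the end, $\Pi\ge-\|\cJ^{1/2}F\cJ^{1/2}\|_\HS^2$, which proves the lemma. \qed

\subsection{Proof of Lemma~\ref{lem:comp}}
Let $\cJ_1,\cJ_2$ be the restrictions of $\cJ_W$ to the two blocks. Let $\{A_i\}$ and $\{A'_j\}$ be orthonormal bases of the Hermitian matrices of sizes $n$ and $m$. Then $\{A_i\otimes A'_j\}$ is an orthonormal basis of the Hermitian matrices of size $nm$. The two off-diagonal blocks of $F$ contribute equally, so
\[
\|\cJ_W^{1/2}F\cJ_W^{1/2}\|_\HS^2=2\sum_{i,j}\Big[\tr\big(U(\cJ_1^{1/2}A_i\otimes\cJ_2^{1/2}A'_j)\big)\Big]^2=2\tr\big(U\cdot(\cJ_1\otimes\cJ_2)(U)\big).
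\]
Moreover,
\[
4(\cJ_1\otimes\cJ_2)(U)=(W_1\otimes W_2)U+U(W_1\otimes W_2)+(W_1\otimes I)U(I\otimes W_2)+(I\otimes W_2)U(W_1\otimes I).
\]
By cyclicity of the trace, the squared norm equals
\[
\tr\big(U^2(W_1\otimes W_2)\big)+\tr\big(U(W_1\otimes I)U(I\otimes W_2)\big).
\]
To rewrite the second term, use $\tr(CC')=\tr(C^\Gamma C'^\Gamma)$ and $\big((W_1\otimes I)U(I\otimes W_2)\big)^\Gamma=(W_1\otimes W_2^\top)U^\Gamma$. Both identities are immediate for tensor products and extend by linearity. This proves the stated equality. Since $U$ and $U^\Gamma$ are Hermitian with norm at most $1$, each of the two terms is at most $\tr W_1\tr W_2\le(\tr W)^2/4$. \qed

\subsection{Proof of Lemma~\ref{lem:reject}}
Both $S_j$ and $\bar S$ have the form $qs+sq$ with $\|s\|_F\le\rho$. Thus $\|S\|_{W,*}\le2\rho$ by Lemma~\ref{lem:dom}, and it suffices to show that $\|F(S)-BS\|_W^2>\delta^2/2$. This is immediate for a rejection in Line~\ref{line:r2}. For a rejection in Line~\ref{line:r1}, recall that $\tr W\le w$ and $\|F(S_j)\|_\op\le3\rho$. Definition~\ref{def:clip} with $P'=F(S_j)$ then gives
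\[
\delta^2<\|P_j-BS_j\|_W^2\le\|F(S_j)-BS_j\|_W^2+\delta^2/2. \eqno\square
\]

\subsection{Proof of Corollary~\ref{cor:sdp}}\label{app:sdp}
Add one dimension to absorb unused trace. The matrices $X\succeq0$ with $\tr X\le r$ are then exactly $r$ times the leading blocks of density matrices. For $t\in[-r,r]$, consider \eqref{eq:sdp} with the matrices
\[
\tfrac12\big(A_i\oplus0-(b_i/r)I\big)\quad(i\le m),\qquad \tfrac12\big((t/r)I-C\oplus0\big).
\]
They all have norm at most $1$. Solve this problem to gap $\epsilon/(4r)$, and let $X$ be the rescaled leading block of the solution. Say that $t$ \emph{passes} if $\tr(A_iX)\le b_i+\epsilon/2$ for all $i$ and $\tr(CX)\ge t-\epsilon/2$. This takes one more evaluation to check.

If $t\le\mathrm{OPT}$, the game has value at most $0$, so $t$ passes. In particular, $-r$ passes. After $O(1+\log(r/\epsilon))$ rounds, bisection finds a passing $t$ and some $t'\le t+\epsilon/2$ that either fails or equals $r$. In both cases $\mathrm{OPT}\le t'$, so the matrix found for $t$ has the required properties. \qed

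\section{Characterizing the Computational Cost}\label{app:cost}
\textbf{Implementation of $\mathsf{Clip}$.} We apply the Frank--Wolfe method to $h(P)=\|P-R\|_W^2$ on the set $\{P\in\cH:\|P\|_\op\le3\rho\}$. Starting from $P^{(0)}=0$, let
\[
P^{(i+1)}=\frac{i}{i+2}P^{(i)}-\frac{2}{i+2}\cdot3\rho\operatorname{sign}\big(\cJ_W(P^{(i)}-R)\big),
\]
where the sign function acts on the eigenvalues. We return $P^{(T)}$. All iterates are feasible.

By \cite[Theorem 1]{Jaggi}, $h(P^{(T)})-\min h\le2C_h/(T+2)$, where $C_h$ is the curvature constant. For our quadratic, $C_h=2\sup\|P-P'\|_W^2\le72\rho^2\tr W$, with the supremum taken over feasible pairs. If $\tr W\le w$, the error is at most $144\rho^2w/T$. Since $w\ge32$, this is at most $9\rho^2w^2/(2T)=\delta^2/2$, as Definition~\ref{def:clip} requires.

\medskip\noindent\textbf{Proof of Theorem~\ref{thm:cost}.} We store $G$ as a list of at most $2T$ rank-one maps, and we keep running sums for all averages. In the eigenbasis of $W$, the map $\cJ_W^{-1}$ divides entry $(i,j)$ by the mean of the $i$-th and $j$-th eigenvalues. Thus one pass through the while loop, including $\mathsf{Clip}$, takes $O(T)$ sums, products and eigendecompositions of block-diagonal matrices. There are at most $TN\le T^3$ passes, and the remaining work is smaller.

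For \eqref{eq:sdp}, the second block of every oracle answer is diagonal. By induction, so is the second block of every matrix formed by the algorithm, and operations on that block cost $O(m)$. For classical games the same holds for both blocks. \qed

\section{Proof of Theorem~\ref{thm:lower}}\label{app:lower}
Let $r=T+1$, $\sigma=\min\{1/3,\Lambda/(2\sqrt r)\}$ and $\beta=1/(2\sqrt r)$. Each player's space has the basis $e_0,e_1,\dots,e_{2r}$, and we identify $\mathbb C^{2r}$ with the span of $e_1,\dots,e_{2r}$. For Hermitian $X,Y$, let $x=(X_{j0})_{j\ge1}$ and $y=(Y_{k0})_{k\ge1}$. Every vector $x$ with $\|x\|=1/2$ arises from a density matrix, namely the projection onto $(e_0+2x)/\sqrt2$. The same holds for $y$.

\emph{The instance.} Given orthonormal families $u_1,\dots,u_r$ and $v_1,\dots,v_r$ in $\mathbb C^{2r}$, set $v_{r+1}=0$ and
\begin{gather*}
M=\sigma\sum_{j=1}^r(v_j-v_{j+1})u_j^*,\qquad b=\sigma\beta v_1,\qquad V=\sum_{j,k\ge1}M_{kj}\,e_0e_j^*\otimes e_ke_0^*,\\
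U=V+V^*-I\otimes(be_0^*+e_0b^*).
\end{gather*}
For unit-trace $X$ and $Y$, we have $f(X,Y)=2\operatorname{Re}\,y^*(Mx-b)$.

The map $V$ acts as $M$ from the span of the $e_j\otimes e_0$ to the orthogonal span of the $e_0\otimes e_k$. Hence $\|V+V^*\|_\op=\|M\|_\op\le2\sigma$. On the other hand, $V^\Gamma=(e_0\otimes e_0)\sum_{j,k}M_{kj}(e_j\otimes e_k)^*$ has rank one, with range orthogonal to that of its adjoint. Hence $\|(V+V^*)^\Gamma\|_\op=\|M\|_F\le\sigma\sqrt{2r}$. As $\|b\|\le\sigma/2$, we conclude that $\|U\|_\op\le3\sigma\le1$ and $\|U^\Gamma\|_\op\le2\sigma\sqrt r\le\Lambda$.

\emph{The resisting oracle.} Fix $v_1$ in advance, so that $b$ is fixed. Let $x_t,y_t$ be the vectors associated with the $t$-th query. The answer is determined by the query, $b$, $Mx_t$ and $M^*y_t$. On receiving this query, choose unit vectors
\[
u_t\perp\{u_1,\dots,u_{t-1},x_1,\dots,x_t\},\qquad v_{t+1}\perp\{v_1,\dots,v_t,y_1,\dots,y_t\}.
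\]
After the last query, let $x$ be the vector associated with the output $X$. Choose a unit vector $u_r$ orthogonal to $u_1,\dots,u_T$, to $x_1,\dots,x_T$ and to $x$. Each choice imposes at most $2r-1$ linear conditions, so it is possible.

We have $u_j\perp x_t$ for $j\ge t$, and $v_j\perp y_t$ for $j>t$. Thus $Mx_t$ and $M^*y_t$ depend only on vectors chosen by round $t$, and all answers are consistent with the final game.

\emph{The gap.} The vector $x^\star=\beta\sum_ju_j$ has norm $1/2$ and satisfies $Mx^\star=b$. Hence $\min_{X'}f(X',Y)\le0$ for the output $Y$. Let $v=\sum_{j\le r}v_j$. Then $v^*M=\sigma u_r^*$, so $v^*(Mx-b)=-\sigma\beta$. Taking $y'=-v/(2\sqrt r)$ gives
\[
\max_{Y'}f(X,Y')\ge\frac{\sigma\beta}{\sqrt r}=\frac\sigma{2r}.
\]
The gap is therefore at least $\sigma/(2r)=\min\{1/(6r),\Lambda/(4r^{3/2})\}$. \qed

\end{document}
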